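# UNCLASSIFIABLE FAMILIES OF HYPERFINITE SUBFACTORS: FREE PRODUCTS AND INDICES BELOW 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the irreducible hyperfinite subfactors with a given standard invariant $\mathcal G$ cannot be classified by countable structures, and include a continuum of stably non-isomorphic subfactors, in two cases. In the first, $\mathcal G$ is any nontrivial free product of index greater than 4 which has an irreducible hyperfinite realization, for instance $A_3*A_4$ at index $3+\sqrt5$. In the second, $\mathcal G$ is the Temperley–Lieb–Jones invariant at one of infinitely many indices below 5, the smallest being $(7+\sqrt5)/2=4.618\ldots$.

## 0. Introduction

A hyperfinite subfactor with amenable standard invariant is determined by that invariant [Po1]. Popa conjectured the converse: a non-amenable standard invariant which has one hyperfinite realization should have several, and perhaps uncountably many ([Po1, 5.4.7], [Po3, 6.3.3]).

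Bisch, Nicoara and Popa [BNP] found the first continuous families of irreducible examples. They have the form $R^H\subset R\rtimes K$, where $R$ is the hyperfinite II$_1$ factor, and their smallest index is 6. Brothier and Vaes [BV] showed that the subfactors with standard invariant $A_3*D_4$, also of index 6, are unclassifiable. Afzaly, Morrison and Penneys conjectured the same phenomenon for $A_3*A_4$ [AMP, Question 8].

The closest earlier work is the recent paper of Bisch and Nicoara [BN]. Using angles between central sequence algebras, they obtain a continuum of hyperfinite subfactors with Temperley–Lieb–Jones (TLJ) standard invariant at every integer index $\ge5$. Building on [WW], they do the same at every index $\ge 20$. They also treat free products of TLJ invariants of integer indices $\ge5$. All the examples mentioned so far have index at least 5.

We go beyond these results in three ways.

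- We prove Popa's conjecture for all irreducible free products $\mathcal G_1*\mathcal G_2$, with no assumption on how the hyperfinite realizations of $\mathcal G_1$ and $\mathcal G_2$ arise.
- We prove it for the TLJ invariants of index $3+2\cos\frac{\pi}{2k+1}$, $k\geq 2$. This lowers the smallest known index of non-uniqueness from 5 to $4.618\ldots$.
- In both cases we obtain, besides a continuum, non-classifiability by countable structures. In this sense the conjecture of [AMP] holds.

We do not prove Popa's conjecture in general. In particular we say nothing about TLJ invariants of index below $4.618\ldots$, and we do not enlarge the half-line of [BN].

Our subfactors $N\subset M$ contain an infinite tensor product $D$ of finite dimensional algebras, which is the commutant in $N$, with spectral gap, of a finite subset of $M$. Recovering a fixed algebra from a spectral gap is Popa's method, used for subfactors in [BV]. We compare left and right dimensions over $D$, as is done for quasi-regular inclusions in [PSV], and obtain an analogue of Connes' $T$-invariant. Turbulence is then applied as Sasyk and Törnquist applied it to Araki–Woods factors [ST].

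The main work is to produce the gap. For free products we use a back-and-forth construction based on Popa's free independence theorem [Po2]. Related freeness arguments appear in [Va]. Below index 5 we add leaves to the Dynkin diagram $D_{2k+2}$ and twist them by representations of $PSL_2(\mathbb F_p)$. The idea of twisting leaves by such representations is from [BN].

Section 1 introduces the invariant and collects the results we quote. Section 2 states the main result (Theorem 2.1) and proves it for free products. Section 3 proves it for the indices below 5.

## 1. Preliminaries

Subfactors are finite index inclusions of separable II$_1$ factors, and subalgebras are unital. We write $\tau$ for the trace, $E_A$ for the expectation onto $A$, and $e_A$ for the projection onto $L^2(A)$. Left and right multiplications are denoted by $\mathsf L$ and $\mathsf R$. A *basis* of $B$ over $A$ is a finite family $(m_i)$ with $x=\sum m_iE_A(m_i^*x)$ for all $x\in B$. Two subfactors are *stably isomorphic* if one is isomorphic to an amplification of the other.

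**1.1. Gap sequences.** Let $N\subset M$ be a subfactor and let $(D_j)_{j\ge1}$ be finite dimensional $*$-subalgebras of $N$. Put
$$D^{(m)}=\bigvee_{j>m}D_j,\qquad D=D^{(0)},\qquad M_{[m]}=(D^{(m)})'\cap M.$$
We call $(D_j)$ a *gap sequence* if the following hold.

(i) There are mutually commuting full matrix algebras $C_j\subset M$ with $D_j\subset C_j$.

(ii) $\bigcup_m M_{[m]}$ is weakly dense in $M$.

(iii) There are a finite set $\mathcal F\subset D'\cap M$ and $\kappa>0$ such that
$$\|x-E_D(x)\|_2^2\le\kappa\sum_{y\in\mathcal F}\|[x,y]\|_2^2\qquad(x\in N).$$

Summing over the minimal central projections $q$ of $D_j$, set
$$h_j=\sum_q\frac{\dim(qD_j)}{\tau(q)}\,q,\qquad H_m=h_1\cdots h_m .$$
For $s\in\mathbb R$, the automorphisms $\operatorname{Ad}H_m^{is}$ of the algebras $M_{[m]}$ are compatible and trace preserving. They define an automorphism $\sigma_s$ of $M$. Put
$$\mathcal T=\{s\in\mathbb R:\ \sigma_s=\operatorname{Ad}w\text{ for some unitary }w\in N\}.$$

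**Lemma 1.2.** *We have $s\in\mathcal T$ if and only if $\sum_j(1-|\tau(h_j^{is})|)<\infty$.*

*Proof.* Suppose the series converges. Multiply each $h_j^{is}$ by a phase making its trace non-negative. The partial products then converge in $\|\cdot\|_2$ to a unitary of $D$ which implements $\sigma_s$.

Conversely, let $\sigma_s=\operatorname{Ad}w$ with $w\in N$. Since $\sigma_s$ fixes $\mathcal F$, (iii) gives $w\in D$. The unitary $w_m=H_m^{-is}w$ commutes with $C_1,\dots,C_m$, so it lies in $\bigotimes_{j>m}C_j$. Hence $\tau(w_m)=\tau(h_{m+1}^{is})\tau(w_{m+1})$ and
$$|\tau(w_m)|=\|E_{C_1\otimes\cdots\otimes C_m}(w)\|_2\to1.$$
So the series converges. ∎

**Proposition 1.3.** *All gap sequences of $N\subset M$ give the same set $\mathcal T$.*

*Proof.* Let $(\tilde D_j)$ be a second gap sequence. On $L^2(M)$, let $\operatorname{Tr}_l$ be the canonical trace on $\mathsf L(D)'$, and let $\operatorname{Tr}_r$ be the one on $\mathsf R(\tilde D)'=\langle M,e_{\tilde D}\rangle$. Put $\mathcal Q=\mathsf L(D)'\cap\mathsf R(\tilde D)'$.

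*Both traces are semifinite on $\mathcal Q$.* By (ii) for $(D_j)$ and (iii) for $(\tilde D_j)$,
$$\varepsilon_m=\sup\{\|v-E_{\tilde D}(v)\|_2: v\in\mathcal U(D^{(m)})\}\to0 .$$
Let $y_m$ be the element of minimal $\|\cdot\|_{2,\operatorname{Tr}_r}$ in the closed convex hull of the $ve_{\tilde D}v^*$, $v\in\mathcal U(D^{(m)})$. It commutes with $D^{(m)}$ and satisfies
$$0\le y_m\le1,\qquad \operatorname{Tr}_r(y_m)\le1,\qquad \|y_m-e_{\tilde D}\|_{2,\operatorname{Tr}_r}\le\sqrt2\,\varepsilon_m.$$

Let $z$ be the central projection of $\mathcal Q$ on which $\operatorname{Tr}_r$ is purely infinite. For $a\in M_{[m]}$, the average of $ay_ma^*$ over the unitary group of $D_1\otimes\cdots\otimes D_m$ lies in $\mathcal Q$ and has finite trace. It is therefore annihilated by $z$, and so $zay_m=0$. Letting $m\to\infty$ gives $zae_{\tilde D}=0$ for a dense set of $a\in M$. Thus $z=0$. The argument for $\operatorname{Tr}_l$ is symmetric.

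Consequently $\operatorname{Tr}_l=\operatorname{Tr}_r(\Delta\,\cdot)$ on $\mathcal Q$, with $\Delta$ positive, non-singular and affiliated with the center of $\mathcal Q$.

*The operator $\Delta$ implements both flows.* Replace $D$ by $D^{(m)}$. We get an algebra $\mathcal Q_m\supset\mathcal Q$ and a trace $\operatorname{Tr}_l^m$. An orthonormal basis $(b)$ of $L^2(D_1\otimes\cdots\otimes D_m)$ is a basis of $D$ over $D^{(m)}$, and $\sum b^*b=H_m$. Therefore
$$\operatorname{Tr}_l^m=\operatorname{Tr}_l(\mathsf L(H_m)\,\cdot)\quad\text{on }\mathsf L(D)'.$$
So $\operatorname{Tr}_l^m$ and $\operatorname{Tr}_r$ are semifinite on $\mathcal Q_m$. The center of $\mathcal Q_m$ is contained in $\mathcal Q$, because $\mathcal Q_m\supset\mathsf L(D_1\otimes\cdots\otimes D_m)$. Hence the derivative of $\operatorname{Tr}_l^m$ with respect to $\operatorname{Tr}_r$ on $\mathcal Q_m$ is $\mathsf L(H_m)\Delta$. In particular this operator commutes with $\mathsf L(M_{[m]})\subset\mathcal Q_m$.

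In the same way, $\Delta\,\mathsf R(\tilde H_m)^{-1}$ commutes with $\mathsf R(\tilde M_{[m]})$. It follows that
$$\Delta^{-is}\mathsf L(a)\Delta^{is}=\mathsf L(\sigma_s(a)),\qquad \Delta^{-is}\mathsf R(a)\Delta^{is}=\mathsf R(\tilde\sigma_s(a))\qquad(a\in M).$$
The unit vector $w=\Delta^{-is}1$ thus satisfies $\sigma_s(a)w=w\tilde\sigma_s(a)$ for all $a$. Since $M$ is a factor, $w$ is a unitary. It belongs to $N$, because $e_N\in\mathcal Q$ commutes with $\Delta$. So $\sigma_s=\operatorname{Ad}w\circ\tilde\sigma_s$ with $w\in\mathcal U(N)$. ∎

Thus $\mathcal T$ is an isomorphism invariant of subfactors which have a gap sequence. Write $R=\bigotimes_jM_2(\mathbb C)$. Then $(D_j\otimes M_2(\mathbb C))$ is a gap sequence for $N\bar\otimes R\subset M\bar\otimes R$, because (iii) is an inequality of quadratic forms. By Lemma 1.2 it gives the same set $\mathcal T$. Stably isomorphic subfactors become isomorphic after tensoring with $R$, so $\mathcal T$ is also invariant under stable isomorphism.

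**1.4. The parameter space.** Fix $m_j=2^j$ and $n_j=2^{2^{j^2}}$. Let $\Omega$ be the compact group $\prod_{j\ge1}(\mathbb Z/2)^{m_j}$. For $\omega\in\Omega$, let $u_j(\omega)$ be the proportion of indices $i\le m_j$ with $\omega_{j,i}=1$.

We call a family of subfactors $(\mathcal S_\omega)_{\omega\in\Omega}$ *unclassifiable* if it has the following two properties.

(1) It contains a continuum of subfactors which are pairwise not stably isomorphic, and which remain so after tensoring with $R$.

(2) There is no Borel map $\omega\mapsto\mathfrak M_\omega$ into the countable structures of a countable language such that $\mathcal S_\omega\cong\mathcal S_{\omega'}$ if and only if $\mathfrak M_\omega\cong\mathfrak M_{\omega'}$.

**Proposition 1.5.** *Suppose that*

(a) *each $\mathcal S_\omega$ has a gap sequence with $|\tau(h_j^{is})|=|1-u_j(\omega)+u_j(\omega)n_j^{is}|$ for all $j$ and $s$;*

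(b) *$\mathcal S_\omega\cong\mathcal S_{\omega'}$ whenever $\sum_ju_j(\omega+\omega')^{1/2}<\infty$.*

*Then $(\mathcal S_\omega)$ is unclassifiable.*

*Proof.* For $I\subset\mathbb N$ put $s_I=\frac{\pi}{\log2}\sum_{j\in I}2^{-j^2}$. Then $n_j^{is_I}=\pm1+O(4^{-j})$, with the minus sign exactly when $j\in I$. For $|\zeta|=1$ we have $1-|1-u+u\zeta|^2=u(1-u)|1-\zeta|^2$. So Lemma 1.2 gives
$$s_I\in\mathcal T(\mathcal S_\omega)\iff\sum_{j\in I}u_j(\omega)(1-u_j(\omega))<\infty. \tag{1.1}$$

For $I\subset\mathbb N$, choose $\omega$ with $u_j=1/2$ on $I$ and $u_j=0$ elsewhere. By (1.1), sets $I$ with infinite symmetric difference give different invariants $\mathcal T$. This proves (1).

The subgroup $\mathcal I=\{\omega:\sum_{j,i}\omega_{j,i}m_j^{-1/2}<\infty\}$ is Polish for the metric given by this sum. Its translation action on $\Omega$ is turbulent. Indeed, the orbits are dense and meager. Moreover the weights tend to 0, so every local orbit contains all finite modifications of its base point beyond some coordinate, and is therefore somewhere dense.

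By (b), $\mathcal S_\omega\cong\mathcal S_{\omega'}$ when $\omega+\omega'\in\mathcal I$. Hjorth's theorem [Hj] says that a Borel map into countable structures, which sends each orbit of a turbulent action into one isomorphism class, sends a comeager set into one isomorphism class. So if (2) failed, $\mathcal T(\mathcal S_\omega)$ would be constant on a comeager set.

Such a set contains a point $\omega$ for which $I=\{j:u_j(\omega)=0\}$ is infinite. It also contains a point $\omega'$ with $u_j(\omega')=1/2$ for infinitely many $j\in I$. This contradicts (1.1). ∎

We will use two known results. The first is a special case of [Po2, Theorem 0.1(a)].

**Theorem 1.6** (Popa). *Let $Q$ be a diffuse subalgebra of a II$_1$ factor $\mathcal M$, with $Q'\cap\mathcal M$ finite dimensional. Let $\mathcal X\subset\mathcal M$ be a finite set orthogonal to $Q'\cap\mathcal M$, and let $\varepsilon>0$. There is a unitary $u\in Q$ such that, for all $x_i\in\mathcal X$,*
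$$|\tau(x_0ux_1u^*x_2)|<\varepsilon,\qquad|\tau(x_0ux_1u^*x_2ux_3u^*)|<\varepsilon .$$

**Theorem 1.7** (Bourgain–Gamburd [BG]). *Let $\Sigma\subset PSL_2(\mathbb Z)$ be a finite set generating a Zariski dense subgroup. There is a constant $C$ such that, for all large primes $p$ and every vector $\xi$ in a unitary representation of $PSL_2(\mathbb F_p)$, the squared distance from $\xi$ to the invariant vectors is at most $C\sum_{g\in\Sigma}\|g\xi-\xi\|^2$.*

**1.8. Free compositions.** Let $N\subset P$ and $P\subset M$ be irreducible subfactors with standard invariants $\mathcal G_1$ and $\mathcal G_2$. Let $\mathcal C_1$ and $\mathcal C_2$ be the sets of nontrivial irreducible $P$-$P$-bimodules which they generate. The composition is *free* if no tensor product with factors taken alternately from $\mathcal C_1$ and $\mathcal C_2$ has a nonzero central vector. By Frobenius reciprocity, this is equivalent to freeness of the two fusion algebras.

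In that case $N\subset M$ is irreducible, and its standard invariant is the free product $\mathcal G_1*\mathcal G_2$, which depends only on $\mathcal G_1$ and $\mathcal G_2$ ([BJ1], [BJ2]; see also [Val]). Free products of TLJ invariants are the Fuss–Catalan invariants.

## 2. The construction for free products

Here is our main result.

**Theorem 2.1.** *Let $\mathcal G$ be one of the following standard invariants.*

(A) *A free product $\mathcal G_1*\mathcal G_2$, where $\mathcal G_i$ is the standard invariant of an irreducible hyperfinite subfactor of index $d_i>1$, and $d_1d_2>4$.*

(B) *The TLJ invariant of index $3+2\cos\frac{\pi}{2k+1}$, where $k\ge2$.*

*Then there is an unclassifiable family of irreducible hyperfinite subfactors, all with standard invariant $\mathcal G$.*

The hypotheses in (A) cannot be weakened. The only case with $d_1d_2\le4$ is $A_3*A_3$, which is amenable and so has a unique hyperfinite realization. Also, if $\mathcal G_1*\mathcal G_2$ has a hyperfinite realization, then its intermediate subfactor gives hyperfinite realizations of $\mathcal G_1$ and $\mathcal G_2$.

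Part (A) applies to $A_m*A_n$ for all $m,n\ge3$ other than $m=n=3$. By [JMS] and [AMP], an irreducible standard invariant of index in $(4,\frac{21}4]$ has finite depth, or is TLJ, or is $A_3*A_4$ or its dual. So Popa's conjecture holds for every irreducible non-TLJ standard invariant of index at most $\frac{21}{4}$.

We now prepare the proof of (A). Let $N^0\subset P^0$ be an irreducible hyperfinite subfactor of index $d>1$, with Jones tower $(P^0_l)$.

For each nontrivial irreducible $P^0$-bimodule $Y$ occurring in the tower, fix a copy $Y\subset L^2(P_l^0)$. Fix also a finite subset of $Y\cap P_l^0$ which generates $Y$ as a right module, for instance the projection onto $Y$ of a basis. Let $\mathcal Y$ be the countable set consisting of these generators and $e_{N^0}-d^{-1}$. Every $y\in\mathcal Y\cap P^0_l$ is orthogonal to the trivial isotypic component $P^0\cdot((P^0)'\cap P_l^0)$. For $e_{N^0}-d^{-1}$ this is because $N^0\subset P^0$ is irreducible.

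Put $N=N^0\bar\otimes R$ and $P=P^0\bar\otimes R$. Let $P^{(m)}=P^0\otimes M_{2^m}(\mathbb C)$, using the first $m$ tensor factors of $R$. The *coefficient maps* are the bounded operators on $L^2(P)$ given by
$$\phi(x)=E_P(y'^*xy),\qquad y,y'\in\mathcal Y .$$
For $y=y'=e_{N^0}-d^{-1}$ we get $\phi=d^{-1}(E_N-d^{-1})$. We count $E_N-d^{-1}$ itself as the first coefficient map, and we enumerate the others.

**Lemma 2.2.** *Let $A\subset P^{(m)}$ be a full matrix algebra. Let $C=M_{2^r}(\mathbb C)$, and let $F\subset C$ be an abelian $*$-subalgebra. Given $\varepsilon>0$ and finitely many coefficient maps $\phi$, there is an embedding of $C$ into $A'\cap P^{(m+r)}$ such that $F\subset N$ and, on $L^2(A\vee C)=L^2(A)\otimes L^2(C)$,*
$$\|e_{A\vee C}\,\phi\,e_{A\vee C}-(e_A\phi e_A)\otimes e_F\|<\varepsilon .$$

*Proof.* First embed $C$ as the next $r$ tensor factors of $R$. Then $F\subset N$, and $\phi(af)=\phi(a)\otimes f$ for $a\in A$ and $f\in F$.

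Choose $l$ so that $P_l^0$ contains the relevant elements of $\mathcal Y$. Put
$$\mathcal M=P_l^0\otimes M_{2^{m+r}}(\mathbb C),\qquad Q=(A\vee F)'\cap P^{(m+r)}.$$
Then $Q$ is diffuse, and $Q'\cap\mathcal M=(A\vee F)\cdot((P^0)'\cap P_l^0)$ is finite dimensional. This algebra is orthogonal to $\mathcal W=(A\vee C)\ominus(A\vee F)$. It is also orthogonal to all $aya'$ and $ay^*a'$ with $y\in\mathcal Y\cap P_l^0$ and $a,a'\in A\vee F$.

For $u\in\mathcal U(Q)$, $c,c'\in\mathcal W$ and $a\in A\vee F$ we have
$$\begin{aligned}
\langle\phi(ucu^*),a\rangle&=\tau(a^*y'^*\,ucu^*\,y),\\
\langle\phi(a),ucu^*\rangle&=\tau(y\,uc^*u^*\,y'^*a),\\
\langle\phi(ucu^*),uc'u^*\rangle&=\tau(y\,uc'^*u^*\,y'^*\,ucu^*).
\end{aligned}$$
By Theorem 1.6 we can make all these numbers arbitrarily small, for $a,c,c'$ in fixed linear bases. Since $u$ commutes with $A\vee F$, the embedding $c\mapsto ucu^*$ has the required properties. ∎

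**2.3. The back-and-forth construction.** Choose $N_1^0\subset P_1^0$ with standard invariant $\mathcal G_1$. Choose $N_2^0\subset P_2^0$ so that its basic construction $P_2^0\subset\langle P_2^0,e_{N_2^0}\rangle$ has standard invariant $\mathcal G_2$. Form $N_i\subset P_i$ as above.

Since $d_i\ge2$ and $d_1d_2>4$, we can choose $\varepsilon_n>0$ whose sum $\varepsilon$ satisfies
$$\theta^2:=d_1^{-1}+d_2^{-1}+2\varepsilon<1 .$$
Assign to the integers $n=1,2,\dots$ the successive *types*
$$1,2,0,\quad1,2,1,2,0,\quad1,2,1,2,1,2,0,\quad\dots$$

We construct dyadic matrix algebras $C_n$, together with compatible embeddings of $A_n=C_1\otimes\cdots\otimes C_n$ into $\bigcup_mP_1^{(m)}$ and into $\bigcup_mP_2^{(m)}$. At step $n$ we consider the first $n$ coefficient maps on each side, with tolerance $\varepsilon_n$.

*If $n$ has type $i\in\{1,2\}$,* we start on side $3-i$. By hyperfiniteness we can choose $C_n$ there, commuting with $A_{n-1}$ and so large that the following hold:

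- $\|(1-e_{A_n})\phi e_{A_{n-1}}\|<\varepsilon_n$ for the coefficient maps considered on that side;
- $A_n$ contains, within $\varepsilon_n$, the first $n$ terms of a fixed dense sequence in $L^2(P_{3-i})$.

We then embed $C_n$ on side $i$ by Lemma 2.2, with $F=\mathbb C$.

*If $n$ is the $j$-th integer of type 0,* we take $C_n=M_{m_j}(\mathbb C)\otimes M_{n_j}(\mathbb C)$ and let $F_n$ be its diagonal subalgebra. We embed $C_n$ on both sides by Lemma 2.2, with $F=F_n$.

In the limit, $P_1$ and $P_2$ are both identified with $P=\bigotimes_nC_n$, and $F_n\subset N_1\cap N_2$.

Now let $\omega\in\Omega$. If $n$ is the $j$-th integer of type 0, let $\mathsf F$ be the unitary Fourier matrix of size $n_j$ and put
$$v_n(\omega)=\sum_{i\le m_j}e_{ii}\otimes\mathsf F^{\,1-\omega_{j,i}}\in C_n .$$
For all other $n$ put $v_n(\omega)=1$. Define
$$\gamma_\omega=\bigotimes_n\operatorname{Ad}v_n(\omega),\qquad \mathcal S_\omega=\big(N_1\subset\langle P,e_{\gamma_\omega(N_2)}\rangle\big).$$

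The coefficient maps of $\gamma_\omega(N_2)\subset P$ are those of $N_2\subset P$ conjugated by $\gamma_\omega$. Since $\gamma_\omega$ preserves every $C_n$, all our estimates on side 2 remain true, with $F_n$ replaced by $\gamma_\omega(F_n)$.

**Lemma 2.4.** *$\mathcal S_\omega$ is a free composition. In particular it is irreducible, with standard invariant $\mathcal G_1*\mathcal G_2$.*

*Proof.* Put $\Pi_n=e_{A_n}-e_{A_{n-1}}$. Suppose that $n$ has type $i\in\{1,2\}$, that $n+1$ has type $3-i$, and that $\phi$ is one of the first $n$ coefficient maps of side $i$. Step $n$ gives $\|e_{A_n}\phi\Pi_n\|<\varepsilon_n$. Together with step $n+1$, this yields
$$\|(1-\Pi_{n+1})\phi\Pi_n\|<\varepsilon_n+\varepsilon_{n+1}.\tag{2.1}$$

Let $Y_1\otimes_P\cdots\otimes_PY_r$ be an alternating product as in 1.8. The vectors $\xi=(y_1\otimes\cdots\otimes y_r)a$, where $y_t$ is one of the chosen generators of $Y_t$ and $a\in\bigcup A_n$, form a total set.

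Let $n\to\infty$ along integers such that $n,\dots,n+r$ have alternating nonzero types, starting with the side of $Y_1$. Take trace zero unitaries $w_n\in C_n$. For two vectors $\xi,\xi'$ as above and $n$ large,
$$\langle w_n\xi w_n^*,\xi'\rangle=\langle\phi_r\cdots\phi_1(w_n),\,a'w_na^*\rangle,\qquad\phi_t(x)=E_P(y_t'^*xy_t).$$
By (2.1), the distance from $\phi_r\cdots\phi_1(w_n)$ to the range of $\Pi_{n+r}$ tends to 0. On the other hand $a'w_na^*\in A_n$. So $w_n\xi w_n^*\to0$ weakly for every vector $\xi$, and there is no nonzero central vector. ∎

If $n$ is the $j$-th integer of type 0, put $D_j=F_n\cap\gamma_\omega(F_n)$. The corner of $D_j$ under $e_{ii}\otimes1$ is $\mathbb C^{n_j}$ if $\omega_{j,i}=1$, and $\mathbb C$ otherwise. Moreover $e_{F_n}e_{\gamma_\omega(F_n)}=e_{D_j}$.

**Lemma 2.5.** *$(D_j)$ is a gap sequence for $\mathcal S_\omega$.*

*Proof.* We have $D\subset N_1\cap\gamma_\omega(N_2)$. So $D$ commutes with $e=e_{\gamma_\omega(N_2)}$, and conditions (i) and (ii) of 1.1 are clear.

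Write $E_1=E_{N_1}$ and $E_2=E_{\gamma_\omega(N_2)}$, viewed as projections on $L^2(P)$. We define inductively orthogonal decompositions
$$L^2(A_n)\ominus L^2(A_n\cap D)=\mathcal L_1^n\oplus\mathcal L_2^n,$$
starting from $\mathcal L^0_i=0$. If $n$ has type $i\in\{1,2\}$, add the range of $\Pi_n$ to $\mathcal L_i^{n-1}$ and leave the other summand unchanged. If $n$ is the $j$-th integer of type 0, put
$$\begin{aligned}
\mathcal L_1^n&=(\mathcal L_1^{n-1}\otimes D_j)\oplus\big(L^2(A_{n-1})\otimes(C_n\ominus F_n)\big),\\
\mathcal L_2^n&=(\mathcal L_2^{n-1}\otimes D_j)\oplus\big(L^2(A_{n-1})\otimes(F_n\ominus D_j)\big).
\end{aligned}$$
Note that $F_n\ominus D_j$ is orthogonal to $\gamma_\omega(F_n)$.

Let $Q_i^n$ be the projection onto $\mathcal L_i^n$. In every case, the estimate of Lemma 2.2 shows that $\|Q_i^n(E_i-d_i^{-1})Q_i^n\|$ increases by at most $\varepsilon_n$ at step $n$. Hence
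$$\|Q_i^nE_i\|^2=\|Q_i^nE_iQ_i^n\|\le d_i^{-1}+\varepsilon .$$
For $\xi\in\mathcal L_1^n\oplus\mathcal L_2^n$ it follows that
$$\|\xi\|=\Big(\sum_i\|Q_i^n\xi\|^2\Big)^{1/2}\le\theta\|\xi\|+\Big(\sum_i\|\xi-E_i\xi\|^2\Big)^{1/2}.$$
By density, this inequality between the outer terms holds for all $\xi\perp L^2(D)$. For $x\in N_1$ and $\xi=x-E_D(x)$ it gives
$$(1-\theta)^2\|x-E_D(x)\|_2^2\le\|x-E_2(x)\|_2^2=\tfrac{d_2}2\|[x,e]\|_2^2 .$$
This is (iii) with $\mathcal F=\{e\}$. ∎

*Proof of Theorem 2.1 (A).* We check the hypotheses of Proposition 1.5. The element $h_j$ equals $m_jn_j$ on a projection of trace $u_j(\omega)$, and equals $m_j$ on its complement. This gives (a).

If $n$ is the $j$-th integer of type 0, then $\|v_n(\omega')v_n(\omega)^*-1\|_2\le2u_j(\omega+\omega')^{1/2}$. Under the assumption of (b), the product of these unitaries converges to a unitary $w\in P$ with $\gamma_{\omega'}=\operatorname{Ad}w\circ\gamma_\omega$. The basic constructions of two inner conjugate subfactors of $P$ are isomorphic by a map which is the identity on $P$. Thus $\mathcal S_\omega\cong\mathcal S_{\omega'}$. ∎

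## 3. The construction below index 5

Fix $k\ge2$. Put $\lambda_0=4\cos^2\frac{\pi}{4k+2}$ and $\lambda=\lambda_0+1=3+2\cos\frac\pi{2k+1}$. In this section, constants depend only on $k$ unless stated otherwise. For operators, $\|\cdot\|_1$ denotes the trace norm.

**3.1. Two kinds of commuting squares.** Let $P\subset Q$ be a subfactor with principal graph $D_{2k+2}$ [Ka]. It has index $\lambda_0$. Let $X={}_PL^2(Q)_Q$. We write relative tensor products as products, and $d(\cdot)$ for the statistical dimension.

The irreducible $Q$-$P$-bimodules and $P$-$P$-bimodules generated by $X$ form the sets
$$V=\{a_1,\dots,a_k\},\qquad J=\{c_0,b_1,\dots,b_{k-1},c_1,c_2\},$$
where $c_0$ is the trivial bimodule. We have $Xa=\bigoplus_{i\sim a}i$, where
$$c_0\sim a_1,\qquad b_i\sim a_i,\ a_{i+1},\qquad c_1,c_2\sim a_k .$$
The bimodule $y=b_1$ is self-conjugate and satisfies $X\bar X=c_0\oplus y\subset y^2$. So every large power of $y$ contains all of $J$.

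For $w=\bigoplus_{a\in V}\nu_a\,a$ with all $\nu_a\ge1$, put
$$A(w)=\operatorname{End}(w),\qquad B^\circ(w)=\operatorname{End}(Xw),\qquad B(w)=B^\circ(w)\oplus A(w).$$
Embed $A(w)$ diagonally in $B(w)$. Give the two summands their normalized categorical traces, with weights $\lambda_0/\lambda$ and $1/\lambda$. Combining bases of the two summands gives a basis $(m_i)$ of $B(w)$ over $A(w)$ with $\sum m_im_i^*=\lambda$.

The inclusion graph is $D_{2k+2}$ with one new leaf $o_a$ attached to each $a\in V$. Let $p_a$ and $q_i$ denote the minimal central projections of $A(w)$ and $B(w)$. For any leaf $c$ attached to $a$, old or new, we have $q_cB(w)=q_cA(w)$ and $E_{A(w)}(q_c)=\lambda^{-1}p_a$.

Tensoring with the identity of $y$ embeds $A(w)\subset B(w)$ into $A(wy)\subset B(wy)$. This is a nondegenerate commuting square, since it is one on each of the two summands.

For the second kind of square, let $\Gamma=PSL_2(\mathbb Z)=\langle g_2\rangle*\langle g_3\rangle$, where $g_n$ has order $n$. With $\zeta=e^{2\pi i/3}$, put
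$$z_2=q_{o_{a_1}}-q_{c_0},\qquad z_3=q_{o_{a_k}}+\zeta q_{c_1}+\zeta^2q_{c_2}.$$
Give $z_2A(w)$, $z_3A(w)$ and $z_3^*A(w)$ the degrees $g_2$, $g_3$ and $g_3^{-1}$, and give their orthogonal complement the degree 1. This is a $\Gamma$-grading of the $*$-algebra $B(w)$. The subalgebra $A(w)$ has degree 1, and $E_{A(w)}$ vanishes in all other degrees.

For a unitary representation $\rho$ of $\Gamma$ on $\mathbb C^r$, write $M_r=M_r(\mathbb C)$ and define
$$\iota_\rho:B(w)\to B(w)\otimes M_r=B(\mathbb C^r\otimes w),\qquad\iota_\rho(x)=x\otimes\rho(\deg x).$$
This is a trace preserving $*$-homomorphism, equal to $x\mapsto x\otimes1$ on $A(w)$. It commutes with the expectations, and $\iota_\rho(B(w))M_r$ spans $B(w)\otimes M_r$. So it also gives a nondegenerate commuting square. Its range commutes with $\rho(\Gamma)'\subset M_r$ and is $\tau$-independent from it.

We first study a single step of the tower. Let $w_0=\bigoplus_{a\in V}a$. Write $A\subset B$ and $A^+\subset B^+$ for the inclusions attached to $w_0$ and $w_0y$, so that $A=\mathbb C^V$. For $x,x'\in B$ define an operator on $L^2(A^+)$ by
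$$\Phi_{x,x'}(\xi)=E_{A^+}(x\xi x').$$
These operators preserve $L^2(A)$ and $\mathcal K=L^2(A^+)\ominus L^2(A)$.

**Lemma 3.2.** *Let $\mathcal K_0\ne0$ be a subspace of $\mathcal K$ which is invariant under all $\Phi_{x,x'}$. Then $\operatorname{Tr}(\Phi_{z,q_b}|_{\mathcal K_0})\ne0$ for some $z\in\{z_2,z_3\}$ and some $b\in\{b_1,\dots,b_{k-1}\}$.*

*Proof.* Suppose all these traces vanish. We have $\langle\Phi_{q_c,q_b}\xi,\xi\rangle=\|q_c\xi q_b\|_2^2$. This is zero when $c$ is a new leaf, because $q_c$ and $q_b$ then lie in different summands of $B^+$. Since $\zeta$ and $\zeta^2$ are linearly independent over $\mathbb R$, it follows that
$$q_{c_n}\mathcal K_0\,q_b=0\qquad\text{for }n=0,1,2\text{ and all }b.$$

A basis $(m_i)$ of $B$ over $A$ is also a basis of $B^+$ over $A^+$. The formula $x\xi=\sum_i\Phi_{x,m_i}(\xi)m_i^*$ and its mirror image show that $B\mathcal K_0$ and $\mathcal K_0B$ have the same span. So, with $B^\circ=B^\circ(w_0)$, the span of $B^\circ\mathcal K_0$ is a $B^\circ$-bimodule. By the commuting square condition, it is isomorphic to $B^\circ\otimes_A\mathcal K_0$ as a $B^\circ$-$A$-bimodule, and to $\mathcal K_0\otimes_AB^\circ$ as an $A$-$B^\circ$-bimodule.

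Let $W$ be its $J\times J$ multiplicity matrix. Put $U_{aa'}=\dim p_a\mathcal K_0p_{a'}$, and let $G$ be the $V\times J$ incidence matrix. Then
$$GW=UG,\qquad WG^t=G^tU,\qquad W_{c_nb}=0 .$$
Also $W_{c_0c_0}=0$. Indeed, $q_{c_0}B^+q_{c_0}=\operatorname{End}(c_0y)=\mathbb Cq_{c_0}$, while $B\mathcal K_0$ is orthogonal to $B$.

Rows $c_1$ and $c_2$ of $WG^t=G^tU$ give $U_{a_ka}=0$ for $a\ne a_1,a_k$, and
$$U_{a_ka_1}=W_{c_1c_0}=W_{c_2c_0}.$$
The $(a_k,c_0)$ entry of $GW=UG$ gives $U_{a_ka_1}\ge W_{c_1c_0}+W_{c_2c_0}$. Hence $U_{a_ka_1}=0$, and row $a_k$ of $U$ is a multiple of $\delta_{a_k}$.

The matrix $U$ commutes with the tridiagonal matrix $GG^t$, for which $\delta_{a_k}$ is cyclic. So $U$ is scalar. Finally $U_{a_1a_1}=W_{c_0c_0}+W_{c_0b_1}=0$. Thus $\mathcal K_0=0$, a contradiction. ∎

**Lemma 3.3.** *Let $\Sigma$ be as in Theorem 1.7. There is $c_\Sigma>0$ such that, for every $L$, the following holds for all sufficiently large primes $p$. If $\pi$ is a unitary representation of $PSL_2(\mathbb F_p)$ without invariant vectors, and $S\ge0$ has rank at most $L$, then*
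$$\sum_{g\in\Sigma}\|\pi(g)S\pi(g)^*-S\|_1\ge c_\Sigma\operatorname{Tr}S .$$

*Proof.* Let $S_0$ be the average of the conjugates of $S^{1/2}$. Nontrivial irreducible representations of $PSL_2(\mathbb F_p)$ have dimension at least $(p-1)/2$. So $\|S_0\|^2\le\frac2{p-1}\|S_0\|_{HS}^2$. Also
$$\|S_0\|_{HS}^2=\operatorname{Tr}(S_0S^{1/2})\le\|S_0\|(L\operatorname{Tr}S)^{1/2}.$$
Thus $\|S_0\|_{HS}^2\le\frac{2L}{p-1}\operatorname{Tr}S$, and $\|S^{1/2}-S_0\|_{HS}^2\ge\frac12\operatorname{Tr}S$ for large $p$. Now apply Theorem 1.7 to the vector $S^{1/2}$, and then the Powers–Størmer inequality. ∎

For a representation $\rho$ of $\Gamma$ on $\mathbb C^r$, put
$$\mathcal H(\rho)=L^2(B^+\otimes M_r)\ominus L^2\big(\iota_\rho(B)\vee\rho(\Gamma)'\big).$$
This is a $B$-bimodule through $\iota_\rho$, and it is invariant under $e=e_{A^+\otimes M_r}$.

**Proposition 3.4.** *There is $c>0$ such that, for every $L$, the following holds for all sufficiently large primes $p$. Let $\rho$ be a finite dimensional unitary representation of $PSL_2(\mathbb F_p)$ without invariant vectors. Then every positive $B$-bimodular operator $T$ on $\mathcal H(\rho)$ of rank at most $L$ satisfies*
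$$\|[T,e]\|_1\ge c\operatorname{Tr}T .$$

*Proof.* Put $\delta=\|[T,e]\|_1$. We have $\sum m_iem_i^*=1$, and $T$ commutes with the $m_i$. Hence $\operatorname{Tr}T\le(\sum\|m_i\|^2)\operatorname{Tr}(eTe)$. So it suffices to bound $\operatorname{Tr}(eTe)$ by a constant times $\delta$.

We have
$$e\mathcal H(\rho)=\big(L^2(A)\otimes(M_r\ominus\rho(\Gamma)')\big)\ \oplus\ \big(\mathcal K\otimes M_r\big).$$
Let $\Gamma\times\Gamma$ act on $M_r$ by $\pi(g,h)m=\rho(g)m\rho(h)^*$. For homogeneous $x,x'\in B$, give $\Phi_{x,x'}$ the degree $\gamma=(\deg x,(\deg x')^{-1})$. The compression of $\mathsf L(x)\mathsf R(x')$ to $e\mathcal H(\rho)$ is $\Phi_{x,x'}\otimes\pi(\gamma)$. It preserves both summands. Its commutator with $eTe$ has trace norm at most $2\|x\|\|x'\|\delta$.

We treat the two summands separately. Let $\mathcal E$ denote $L^2(A)$ or $\mathcal K$, and let $T_0$ be the compression of $T$ to the corresponding summand.

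*A graded algebra.* Let $\mathcal B_\gamma\subset\operatorname{End}(\mathcal E)$ be the span of the products of operators $\Phi_{x,x'}$ of total degree $\gamma$. Then $\mathcal B_\gamma\mathcal B_{\gamma'}\subset\mathcal B_{\gamma\gamma'}$ and $\mathcal B_\gamma^*=\mathcal B_{\gamma^{-1}}$. For $\beta\in\mathcal B_\gamma$ we have
$$\|[T_0,\beta\otimes\pi(\gamma)]\|_1\le C_\beta\,\delta,\tag{3.1}$$
where $C_\beta$ does not depend on $\rho$ or $T$.

Fix a partition of unity $(f_i)$ by minimal projections of $\mathcal B_1$. A nonzero element of $f_{i'}\mathcal B_\gamma f_i$ is a multiple of a partial isometry from $f_i$ onto $f_{i'}$. So the existence of such an element, for some $\gamma$, is an equivalence relation on the indices. For the same reason, the sets
$$\Lambda_i=\{\gamma\in\Gamma\times\Gamma:\ f_i\mathcal B_\gamma f_i\ne0\}$$
are groups, and equivalent indices give conjugate groups. These groups do not depend on $\rho$.

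Let $S_i$ be the partial trace over $\mathcal E$ of $f_iT_0f_i$. Its rank is at most $L\dim\mathcal E$. For $\gamma\in\Lambda_i$, apply (3.1) to an element of $f_i\mathcal B_\gamma f_i$ which is unitary on $f_i\mathcal E$. This gives
$$\|\pi(\gamma)S_i\pi(\gamma)^*-S_i\|_1\le C_\gamma\,\delta.\tag{3.2}$$
We now use Lemma 3.3 to deduce that $\operatorname{Tr}S_i\le C\delta$. Summing over $i$ will finish the proof.

*The case $\mathcal E=L^2(A)$.* Only degrees of the form $(g,g)$ occur. The operators $\Phi_{x,x^*}$, with $x$ a matrix unit in one of the blocks $b_i$, show that $\mathcal B_1=\operatorname{End}(\mathcal E)$. So we may take for the $f_i$ the projections onto the lines $\mathbb Cp_a$, and then all the $\Lambda_i$ coincide.

The operators $\Phi_{z_2,z_2^*}$ and $\Phi_{z_3,z_3^*}$ are nonzero multiples of two of the $f_i$. Hence $\Lambda_i$ contains $(g_2,g_2)$ and $(g_3,g_3)$. The representation $\operatorname{Ad}\rho$ has no invariant vectors in $M_r\ominus\rho(\Gamma)'$. So (3.2) and Lemma 3.3 give the bound.

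*The case $\mathcal E=\mathcal K$.* We claim that $\Lambda_i^0=\{g:(g,1)\in\Lambda_i\}$ is Zariski dense.

First, $\Lambda_i^0$ is nontrivial. The sum of the $f_{i'}$ over the class of $i$ projects onto an invariant subspace. By Lemma 3.2, $f_{i'}\Phi_{z,q_b}f_{i'}\ne0$ for some $z$, some $b$, and some $i'$ in this class. Since $q_b$ has degree 1, the group $\Lambda_{i'}^0$ contains $g_2$ or $g_3$. Its conjugate $\Lambda_i^0$ is therefore nontrivial.

Second, the projection $\Lambda_i^1$ of $\Lambda_i$ to the first factor has finite index in $\Gamma$. Let $0\ne\xi\in p_a\mathcal K$, and let $0\ne x\in p_{a'}Bp_a$ be homogeneous. Then $x\xi\ne0$, because $E_{A^+}(x^*x)$ is a positive multiple of $p_a$. So there is a homogeneous $x'$ with $0\neq\Phi_{x,x'}(\xi)\in p_{a'}\mathcal K$.

Taking for $x$ the matrix units of the blocks $b_i$, we can move between any two vertices of $V$ with first degree 1. Taking $x=z_2$ or $z_3$, we produce the first degrees $g_2$ and $g_3$. Hence for every $g\in\Gamma$ there are $h$ and $i'$ with $f_{i'}\mathcal B_{(g,h)}f_i\ne0$. For each $i'$ in the class of $i$, fix $(g_{i'},h_{i'})$ with $f_i\mathcal B_{(g_{i'},h_{i'})}f_{i'}\ne0$. Composing, we get $\Gamma=\bigcup_{i'}g_{i'}^{-1}\Lambda_i^1$.

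Now $\Lambda_i^0$ is a nontrivial normal subgroup of the Zariski dense group $\Lambda_i^1$. Since $PSL_2(\mathbb C)$ is simple, $\Lambda_i^0$ is Zariski dense, as claimed.

Choose a finite set $\Sigma_i\subset\Lambda_i^0$ generating a Zariski dense subgroup. The representation $g\mapsto\pi(g,1)$ is a multiple of $\rho$, so it has no invariant vectors. Again (3.2) and Lemma 3.3 give the bound. ∎

**3.5. The towers.** The group $PSL_2(\mathbb F_p)$ has at least $(p-5)/4$ inequivalent irreducible representations of dimension $p+1$. Their characters have absolute value at most 2 away from the identity.

Suppose that $w_{j-1}$ is defined. Choose a prime $p\ge7$ so large that Proposition 3.4 applies with
$$L=(\dim A(w_{j-1}))^2\dim B,$$
and so large that there are $m_jn_j$ inequivalent representations $\rho_{i,l}$ as above, indexed by $i\le m_j$ and $l\le n_j$. For $\omega\in\Omega$ put
$$\rho_j^\omega=\bigoplus_{i\le m_j}\rho^{(i)},\qquad
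\rho^{(i)}=\begin{cases}\rho_{i,1}\oplus\rho_{i,2}\oplus\cdots\oplus\rho_{i,n_j}&\text{if }\omega_{j,i}=1,\\[2pt] \rho_{i,1}^{\oplus n_j}&\text{if }\omega_{j,i}=0.\end{cases}$$
Its dimension $r_j=m_jn_j(p+1)$ does not depend on $\omega$.

Let $w_j=(\mathbb C^{r_j}\otimes w_{j-1})y$, $A_j=A(w_j)$ and $B_j=B(w_j)$. Embed $B_{j-1}$ in $B_j$ by $\iota_{\rho_j^\omega}$, followed by tensoring with $y$. Let $\mathcal S_\omega=(N\subset M)$ be the tracial closure of $\bigcup A_j\subset\bigcup B_j$. Finally put
$$C_j=M_{r_j}\subset A_j,\qquad D_j=\rho_j^\omega(\Gamma)'\cap C_j .$$

Right multiplication by $y$ acts on $V$ by a symmetric non-negative matrix with positive eigenvector $(d(a))_a$. Therefore the multiplicities $\nu_a$ in the bimodules $w=w_j$ satisfy
$$C^{-1}\le\nu_a/d(w)\le C,\tag{3.3}$$
with $C$ independent of $j$.

**Lemma 3.6.** *$\mathcal S_\omega$ is an irreducible hyperfinite subfactor of index $\lambda$, with TLJ standard invariant.*

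*Proof.* Insert the algebras $B(\mathbb C^{r_j}\otimes w_{j-1})$ into the tower. By (3.3), the traces of all minimal central projections in the refined tower are bounded below.

Let $z$ be central in $M$. Its expectations onto two consecutive algebras are central, so they are functions $f,f'$ on $J\cup\{o_a:a\in V\}$. Far out in the tower,
$$|f(i)-f'(i')|^2\,\tau(q_iq'_{i'})\le\|f-f'\|_2^2\to0 .$$
The number $\tau(q_iq'_{i'})$ is bounded below in the following cases.

- In a step $\iota_\rho$: if $i=i'$, or if $i$ and $i'$ are leaves at the same vertex. Here we use that the spectral projections of $\rho(g_2)$ and $\rho(g_3)$ have normalized trace at least $1/6$, by the character bound.
- In a step $y$: if $i'\subset iy$, or if $i=o_a$ and $i'=o_{a'}$ with $a'\subset ay$.

Large powers of $y$ contain all of $J$, and $c_0$ and $o_{a_1}$ are leaves at the same vertex. So any $i$ is joined to any $i'$ by a chain of such pairs of one fixed length. Thus the oscillation of $f$ tends to 0, and $M$ is a factor.

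Now let $z\in N'\cap M$, and let $q^{(j)}$ be the central projection of $B_j$ at the leaf $c_0$. Since $q^{(j)}(A_j'\cap B_j)=\mathbb Cq^{(j)}$, there are bounded scalars $t_j$ with $\|q^{(j)}(z-t_j)\|_2\to0$. The sequence $(q^{(j)})$ is central in the factor $M$, so
$$\|q^{(j)}(z-t_j)\|_2^2=\tau(q^{(j)})\|z-t_j\|_2^2+o(1).$$
As $\tau(q^{(j)})$ is bounded below, $z$ is scalar.

A basis of $B_0$ over $A_0$ is a basis of $M$ over $N$, so $[M:N]=\lambda$. By [JMS], an irreducible subfactor of index in $(4,5)$ has TLJ standard invariant unless its index is one of
$$\tfrac{5+\sqrt{13}}2,\qquad4.377\ldots,\qquad\tfrac{5+\sqrt{17}}2,\qquad3+\sqrt3,\qquad\tfrac{5+\sqrt{21}}2=4.791\ldots$$
We have $\lambda=4.618\ldots$ for $k=2$, and $4.8<\lambda<5$ for $k\ge3$. So $\lambda$ is not on this list. ∎

**Lemma 3.7.** *$(D_j)$ is a gap sequence for $\mathcal S_\omega$.*

*Proof.* Condition (i) of 1.1 is clear. Condition (ii) holds because $D^{(j)}$ commutes with $B_j$.

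For (iii), let $\mathcal F$ be a finite group of unitaries spanning $B_0$. Put $\mathcal H_j=L^2(B_j)\ominus L^2(B_{j-1}\vee D_j)$. Then
$$L^2(M)=\big(L^2(B_0)\otimes L^2(D)\big)\oplus\bigoplus_{j\ge1}\mathcal H_j\otimes L^2(D^{(j)}).$$
The projection $e_N$ and the two actions of $B_0$ preserve each summand and act only on its first tensor factor.

The inclusion graph is connected, so the only elements of $A_0$ commuting with $B_0$ are the scalars. By finite dimensionality, this gives (iii) on the first summand.

Let $\xi\in e_N\mathcal H_j$, and let $\eta$ be its projection onto the $B_0$-central vectors. We have
$$2|\mathcal F|\,\|\xi-\eta\|^2=\sum_{v\in\mathcal F}\|[v,\xi]\|^2 .$$
So it remains to prove that $\|\eta\|\le C\|\xi-\eta\|$, with $C$ independent of $j$.

Define $Z:L^2(B_0)\to\mathcal H_j$ by $Zx=x\eta$. It is $B_0$-bimodular. Since $e_N(x\xi)=E_{A_0}(x)\xi$, we have $\|e_NZ-Ze_{A_0}\|_{HS}\le C\|\xi-\eta\|$. Thus $T=ZZ^*$ is positive, $B_0$-bimodular, of rank at most $\dim B$, and
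$$\operatorname{Tr}T\ge\|\eta\|^2,\qquad\|[T,e_N]\|_1\le C\|\eta\|\,\|\xi-\eta\|.\tag{3.4}$$

Next we make $T$ bimodular over $B_{j-1}$. Choose matrix units $e^a_{\alpha\beta}$ of $A_{j-1}$ such that each $e^a_{\beta\beta}$ lies under a minimal projection $p^{a,\beta}$ of $A_0$. The elements
$$v_i=\big(\tau(p^{a,\beta})/\tau(e^a_{\beta\beta})\big)^{1/2}e^a_{\alpha\beta}$$
form a basis of $A_{j-1}$ over $A_0$. By nondegeneracy they also form a basis of $B_{j-1}$ over $B_0$. We have $\tau(e^a_{\beta\beta})=d(a)/d(w_{j-1})$. So (3.3) shows that the ratios of the eigenvalues of $\sum v_i^*v_i$ are bounded independently of $j$.

For an operator $S$ on $\mathcal H_j$ put
$$\Theta(S)=\sum_{i,i'}\mathsf L(v_i)\mathsf R(v_{i'}^*)\,S\,\mathsf L(v_i^*)\mathsf R(v_{i'}).$$
By the basis property, $\Theta(T)$ is $B_{j-1}$-bimodular. Its rank is at most $(\dim A_{j-1})^2\dim B$. Since $v_i\in N$, we have $[\Theta(T),e_N]=\Theta([T,e_N])$. We may assume $\eta\neq0$. The bound on $\sum v_i^*v_i$ then gives
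$$\frac{\|[\Theta(T),e_N]\|_1}{\operatorname{Tr}\Theta(T)}\le C\,\frac{\|[T,e_N]\|_1}{\operatorname{Tr}T}.\tag{3.5}$$

Let $f\in A_{j-1}$ be the projection onto a copy of $w_0$ in $w_{j-1}$. Then $fB_{j-1}f=B$. Up to scaling, $f\mathcal H_jf$ is $\mathcal H(\rho_j^\omega)$, with $e_N$ acting as $e$.

Both $\Theta(T)$ and $[\Theta(T),e_N]$ are $A_{j-1}$-bimodular. Each is therefore a direct sum of blocks indexed by $(a,a')\in V^2$, the block $(a,a')$ being repeated $\nu_a\nu_{a'}$ times. Its restriction to $f\mathcal H_jf$ contains each block once. By (3.3), restricting to $f\mathcal H_jf$ changes the left side of (3.5) by a bounded factor.

After this restriction, Proposition 3.4 bounds that ratio below by $c$. Together with (3.4) and (3.5), this gives $\|\eta\|\le C\|\xi-\eta\|$. ∎

*Proof of Theorem 2.1 (B).* We again check the hypotheses of Proposition 1.5. The $i$-th corner of $D_j$ has trace $1/m_j$. If $\omega_{j,i}=1$, this corner is $\mathbb C^{n_j}$, and $h_j=m_jn_j$ there. If $\omega_{j,i}=0$, it is $M_{n_j}(\mathbb C)$, and $h_j=m_jn_j^2$ there. This gives (a).

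For (b), note that the inclusions $A_j\subset B_j$ and the embeddings $A_{j-1}\to A_j$ do not depend on $\omega$. Let $\iota_j^\omega:B_{j-1}\to B_j$ denote the embedding for $\omega$. The homogeneous components of $B_{j-1}$ are orthogonal, so
$$\|\iota_j^\omega(x)-\iota_j^{\omega'}(x)\|_2\le2u_j(\omega+\omega')^{1/2}\|x\|_2 .$$

Given $x\in B_m$, carry it to $B_n$ along the tower for $\omega$, and regard the result as an element of the factor $M_{\omega'}$ built from $\omega'$. If $\sum_ju_j(\omega+\omega')^{1/2}<\infty$, these elements are bounded and converge in $\|\cdot\|_2$ as $n\to\infty$. The limits define a trace preserving embedding $M_\omega\to M_{\omega'}$ which is the identity on $N$. It is onto, because $N$ has index $\lambda$ in both factors. Thus $\mathcal S_\omega\cong\mathcal S_{\omega'}$. ∎
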